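# The entanglement cost of isotropic states in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the entanglement cost of every $d\times d$ isotropic state equals its entanglement of formation, which is given by the Terhal–Vollbrecht formula. This was previously known only for $d=2$. More strongly, the entanglement of formation of an isotropic state is additive with an arbitrary second state, and the cost satisfies an exponential strong converse. We also prove that the $p\to q$ norms of the qudit depolarizing channel are multiplicative for $1\le p\le2\le q$, and that the logarithmic Sobolev constants of generalized depolarizing semigroups tensorize exactly. The proofs rest on new compression inequalities for $d\times d$ block matrices, obtained from a two-sided variational formula resembling that of Carlen and Lieb.

## 1. Introduction

All spaces are finite dimensional and $d\ge2$. Logarithms are natural, so a Bell pair counts as $\log 2$. We write $\langle X,Y\rangle=\operatorname{Tr}X^*Y$, and $\|\cdot\|_p$ denotes the unnormalized Schatten norm. Put $\eta(x)=-x^2\log x^2$.

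### 1.1 The problem and previous results

The entanglement of formation $E_F(\rho)$ is the least average entanglement entropy of a pure-state decomposition of $\rho$. The entanglement cost $E_C(\rho)$ is the least rate of maximal entanglement needed to prepare many copies of $\rho$, with vanishing error, by local operations and classical communication (LOCC). Hayden, Horodecki and Terhal [2] proved
$$E_C(\rho)=\lim_{n\to\infty}\tfrac1nE_F(\rho^{\otimes n}).\tag{1}$$
Since $E_F$ is not additive in general [3], a formula for $E_F$ does not determine the cost.

Let $\Phi$ be the projection onto $d^{-1/2}\sum_i|ii\rangle$. The *isotropic states* are
$$\rho_{d,F}=F\Phi+(1-F)\frac{I-\Phi}{d^2-1},\qquad 0\le F\le1 .$$
For $F\ge1/d$, let $\alpha\ge\beta\ge0$ solve
$$\alpha^2+(d-1)\beta^2=1,\qquad \alpha+(d-1)\beta=\sqrt{dF},$$
and set $\varphi_d(F)=\eta(\alpha)+(d-1)\eta(\beta)$. Set $\varphi_d=0$ on $[0,1/d]$. The function $\varphi_d$ is continuous and nondecreasing. Let $g_d$ be its convex envelope.

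Terhal and Vollbrecht [4] proved that $E_F(\rho_{d,F})=g_d(F)$. One has $g_2=\varphi_2$, and for $d\ge3$ [4, 5]
$$g_d(F)=\begin{cases}\varphi_d(F),&F\le 4(d-1)/d^2,\\[2pt] \log d-\dfrac{d\log(d-1)}{d-2}\,(1-F),&F\ge4(d-1)/d^2.\end{cases}$$

For two qubits the cost is now known. Vidal, Dür and Cirac [6] treated mixtures of two Bell states, and Tang, Zhu, Bai and Wang [7] treated states with a product vector in their kernel. Fang [8] treated Bell-diagonal states, which include the qubit isotropic states. Dong, Song, Ye, Adesso and Wang [9] then settled all two-qubit states.

For isotropic states with $d\ge3$, the best previous result is Fang's lower bound [8]. It leaves a gap to $g_d$ of at most $2\%$ of $\log d$, and the exact cost is stated there to be open.

### 1.2 New results

**Theorem 1.** Let $\omega$ be a state shared between $AA'$ and $BB'$, where $A$ and $B$ have dimension $d$ and $A',B'$ are arbitrary. Then
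$$E_F(\omega)\ \ge\ g_d\big(\operatorname{Tr}\omega_{AB}\Phi\big)+E_F(\omega_{A'B'}).\tag{2}$$
Consequently, for all $d$, all $F$ and every bipartite state $\sigma$,
$$E_F(\rho_{d,F}\otimes\sigma)=E_F(\rho_{d,F})+E_F(\sigma),\qquad \boxed{E_C(\rho_{d,F})=g_d(F).}$$

Let $\Delta_\lambda(X)=\lambda X+(1-\lambda)(\operatorname{Tr}X)I/d$ be the depolarizing channel. Wilde [10] showed that its parallel and sequential entanglement costs both equal the cost of its Choi state. By Theorem 1, both equal $g_d(\lambda+(1-\lambda)/d^2)$.

**Theorem 2 (strong converse).** Let $1/d<F<1$, and let $a\ge0$ be the slope of a supporting line of $g_d$ at $F$. Suppose $\omega_n$ is prepared by LOCC from a pure state of Schmidt rank at most $e^{nR}$. Then for every $0<\varepsilon\le1$,
$$\Big\|\sqrt{\omega_n}\sqrt{\rho_{d,F}^{\otimes n}}\Big\|_1^2\le\exp\!\Big(-n\big[\varepsilon(g_d(F)-R)-a^2\varepsilon^2\big]\Big).$$
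In particular, the fidelity decays exponentially at every rate $R<g_d(F)$.

For a linear map $\Omega$ between matrix algebras, put $\|\Omega\|_{p\to q}=\sup_{X\neq0}\|\Omega X\|_q/\|X\|_p$.

**Theorem 3.** For $0\le\lambda\le1$, $1\le p\le2\le q\le\infty$ and every completely positive map $\Omega$,
$$\|\Delta_\lambda\otimes\Omega\|_{p\to q}=\|\Delta_\lambda\|_{p\to q}\,\|\Omega\|_{p\to q}.$$

King proved multiplicativity for $p=1$ [11] and for $d=2$ [13]. For $d\geq3$ and $p>1$, earlier results concern special integer exponents [8, 14, 16].

For a full-rank state $\sigma$ with least eigenvalue $s$, define
$$\mathcal L_\sigma(Y)=Y-\operatorname{Tr}(\sigma Y)I,\qquad c(\sigma)=\frac{\log((1-s)/s)}{1-2s},$$
with $c(\sigma)=2$ if $s=1/2$. Beigi, Datta and Rouzé [15] showed that the logarithmic Sobolev constant of $\mathcal L_\sigma$ is $\alpha_2(\mathcal L_\sigma)=1/c(\sigma)$, and that it tensorizes for qubits. In higher dimensions, Dong, Gao, Ou, Yao and Zhou [16] proved tensorization up to the factor $2/(3\log2)\approx0.96$ and asked whether it is exact. We show that it is.

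**Theorem 4.** Let $\sigma=\sigma_1\otimes\dots\otimes\sigma_n$, where the $\sigma_k$ are full-rank states of arbitrary dimensions at least $2$. Put
$$\mathcal E_k(X)=\|X\|_2^2-\|\operatorname{Tr}_k(\sigma_k^{1/2}X)\|_2^2 .$$
For every $X\ge0$ with $\|X\|_2=1$, the relative entropy satisfies
$$D(X^2\|\sigma)\le\sum_{k=1}^nc(\sigma_k)\,\mathcal E_k(X).\tag{3}$$
Hence $\alpha_2\big(\sum_k\mathcal L_{\sigma_k}\big)=\min_k\alpha_2(\mathcal L_{\sigma_k})$.

Here $\mathcal L_{\sigma_k}$ acts on the $k$th factor, and $\mathcal E_k$ is its Dirichlet form in the variable $X=\sigma^{1/4}Y\sigma^{1/4}$. By definition, $\alpha_2$ is the largest constant such that $\alpha_2D(X^2\|\sigma)\le\sum_k\mathcal E_k(X)$ for all such $X$.

### 1.3 Method

Carlen and Lieb [1] write a trace of a matrix power as an infimum over an auxiliary positive matrix, so that operator convexity theorems can be applied. They deduce a Minkowski inequality, and obtain an entropy inequality by differentiating it at the exponent where it is an identity.

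We follow this last step, and use a similar variational formula with two auxiliary matrices, one acting on each side (Lemma 5). The form being minimized is a lower bound for the Hessian of $\|X\|_p^p$. Replacing its weights by block-diagonal majorants decouples the blocks, and the variational formula then identifies their norms. The result extends King's inequality for positive $2\times2$ block matrices [12] to any number of blocks. The direct analogue of King's inequality is false for larger block matrices [17]. Our extension instead retains only two moments of the matrix of block norms.

The Hessian estimate follows ideas of Ball, Carlen and Lieb [18]. Bounding the entanglement lost when one pair is measured is the strategy used for qubits in [9]. The tensorization arguments follow the patterns of [13, 15], and the link between log-Sobolev inequalities and entanglement cost appears in [8]. Standard facts of matrix analysis can be found in [21].

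## 2. A variational formula and two estimates

A *block matrix* means $X=(X_{ij})_{i,j=1}^d$ with $X_{ij}\in M_N$. In this section $1<p<2$. For $C,D>0$ define
$$J_{C,D}(V)=\tfrac12(CV+VD),\qquad Q_p(V;C,D)=\langle V,J_{C,D}^{\,p-2}(V)\rangle .$$
The operator $J_{C,D}$ is positive definite on Hilbert–Schmidt space.

**Lemma 5.**

(a) If $C\le C'$ and $D\le D'$, then $Q_p(V;C,D)\ge Q_p(V;C',D')$.

(b) $Q_p(V;\bigoplus_iC_i,\bigoplus_jD_j)=\sum_{i,j}Q_p(V_{ij};C_i,D_j)$.

(c) For every square matrix $V$,
$$\|V\|_p^2=\inf_{C,D>0}\Big(\frac{\|C\|_p+\|D\|_p}2\Big)^{2-p}Q_p(V;C,D).$$

*Proof.* Part (a) holds because $J_{C,D}\le J_{C',D'}$ and $x^{p-2}$ is operator decreasing. Part (b) holds because $J$ then acts on each block separately.

For (c), take a singular value decomposition $V=\sum_kv_k\,e_kf_k^*$. The map $Tz=\sum_kz_k\,e_kf_k^*$ is an isometry into Hilbert–Schmidt space. The matrix $T^*J_{C,D}T$ is diagonal, with entries
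$$w_k=\tfrac12\big(\langle e_k,Ce_k\rangle+\langle f_k,Df_k\rangle\big),$$
and $\|w\|_p\le\frac12(\|C\|_p+\|D\|_p)$. Since $x^{p-2}$ is operator convex, the operator Jensen inequality gives
$$Q_p(V;C,D)\ge\sum_kv_k^2w_k^{p-2}.$$
By Hölder's inequality,
$$\sum_kv_k^p\le\Big(\sum_kv_k^2w_k^{p-2}\Big)^{p/2}\Big(\sum_kw_k^p\Big)^{(2-p)/2}.$$
Thus $\|V\|_p^2$ is at most the infimum. For the reverse inequality take $C=|V^*|+\epsilon I$ and $D=|V|+\epsilon I$, and let $\epsilon\downarrow0$. ∎

**Lemma 6.** If $X$ is invertible, then for every $V$,
$$\frac{d^2}{du^2}\Big|_{u=0}\|X+uV\|_p^p\ \ge\ p(p-1)\,Q_p(V;|X^*|,|X|).$$

*Proof.* Put
$$H=\begin{pmatrix}0&X\\X^*&0\end{pmatrix},\qquad K=\begin{pmatrix}0&V\\V^*&0\end{pmatrix},\qquad \phi(x)=|x|^p.$$
The eigenvalues $\lambda_k$ of $H$ are nonzero. In an eigenbasis of $H$,
$$\frac{d^2}{du^2}\Big|_{u=0}\operatorname{Tr}\phi(H+uK)=\sum_{k,l}\phi'[\lambda_k,\lambda_l]\,|K_{kl}|^2,$$
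where $\phi'[\cdot,\cdot]$ is the divided difference of $\phi'$. As $\phi'$ is locally absolutely continuous, the triangle inequality and Jensen's inequality give
$$\phi'[x,y]=p(p-1)\int_0^1|vx+(1-v)y|^{p-2}\,dv\ \ge\ p(p-1)\Big(\frac{|x|+|y|}2\Big)^{p-2}.$$
So this second derivative is at least $p(p-1)Q_p(K;|H|,|H|)$.

Now $|H|=|X^*|\oplus|X|$ and $Q_p(V^*;D,C)=Q_p(V;C,D)$. Hence $Q_p(K;|H|,|H|)=2Q_p(V;|X^*|,|X|)$. Also $\operatorname{Tr}\phi(H+uK)=2\|X+uV\|_p^p$, and the lemma follows. ∎

The next lemma is an operator form of the Schur test.

**Lemma 7.** Let $r\ge1$, let $H$ be a Hermitian block matrix, and let $\mu$ be a real symmetric $d\times d$ matrix with $\|H_{ij}\|_r\le\mu_{ij}$. Then there are $G_i\ge0$ such that
$$H\le\bigoplus_iG_i,\qquad\|G_i\|_r\le\|\mu\|_\infty ,$$
where $\|\mu\|_\infty$ is the operator norm.

*Proof.* By perturbation and compactness we may assume that all $\mu_{ij}>0$. Let $w$ be a Perron vector, so that $w_i>0$ and $\mu w=\|\mu\|_\infty w$. Set
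$$G_i=\sum_j\frac{w_j}{w_i}|H_{ji}|.$$
Then $\|G_i\|_r\le(\mu w)_i/w_i=\|\mu\|_\infty$. Polar decomposition and Cauchy–Schwarz give
$$|\langle\xi_i,H_{ij}\xi_j\rangle|\le\frac{w_j}{2w_i}\langle\xi_i,|H_{ji}|\xi_i\rangle+\frac{w_i}{2w_j}\langle\xi_j,|H_{ij}|\xi_j\rangle .$$
Summing over $i,j$ yields $\langle\xi,H\xi\rangle\le\sum_i\langle\xi_i,G_i\xi_i\rangle$. ∎

## 3. Compression inequalities

### 3.1 A Taylor bound

Given a block matrix $X$ and an exponent $r\geq1$, write
$$m_{ij}=\|X_{ij}\|_r,\qquad X_{ij}=m_{ij}Z_{ij},\qquad\|Z_{ij}\|_r=1.\tag{4}$$
If $m_{ij}=0$, choose any $Z_{ij}$ of norm one. Given also numbers $b_1,\dots,b_d>0$, put
$$\nu=m-\operatorname{diag}(b),\qquad\gamma=\|\nu\|_2,\qquad\ell_{ij}(u)=\frac{b_i+b_j}2+u\gamma .\tag{5}$$

**Proposition 8.** Let $1<p<2$, $r\in\{p,2\}$ and $\kappa=N^{1/p-1/r}$. Suppose that all $X_{ii}$ are invertible and that one of the following holds:

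(i) $X\ge0$;

(ii) $r=2$ and all $b_i$ are equal.

Then
$$\begin{aligned}\|X\|_p^p\ \ge\ &\sum_i\big(b_i^p+pb_i^{p-1}\nu_{ii}\big)\|Z_{ii}\|_p^p\\&+\kappa^{p-2}\sum_{i,j}\nu_{ij}^2\|Z_{ij}\|_p^2\int_0^1(1-u)\,p(p-1)\,\ell_{ij}(u)^{p-2}\,du .\end{aligned}\tag{6}$$

*Proof.* Let $P=\bigoplus_ib_iZ_{ii}$, $V=X-P$ and $X(u)=P+uV$. Thus $V_{ij}=\nu_{ij}Z_{ij}$. We claim that for each $u\in[0,1]$ there are $C_i,D_i\ge0$ with
$$|X(u)^*|\le\bigoplus_iC_i,\qquad|X(u)|\le\bigoplus_iD_i,\qquad\|C_i\|_r,\ \|D_i\|_r\le b_i+u\gamma .\tag{7}$$

In case (i), $X(u)=(1-u)P+uX\ge0$ and $V$ is Hermitian. The matrix $(|\nu_{ij}|)$ has operator norm at most $\gamma$. Lemma 7 gives $V\le\bigoplus_iG_i$ with $\|G_i\|_r\le\gamma$. Take $C_i=D_i=b_iZ_{ii}+uG_i$.

In case (ii), write $b_i=\beta$. The matrix $\mu=\beta I+u\nu=(1-u)\beta I+um$ has entries $\mu_{ij}=\|X(u)_{ij}\|_2$, and $\|\mu\|_\infty\le\beta+u\gamma$. By Hölder's inequality,
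$$\|(X(u)^*X(u))_{jk}\|_1\le(\mu^{\mathsf T}\mu)_{jk}.$$
Lemma 7 with exponent $1$ gives $X(u)^*X(u)\le\bigoplus_iG_i$ with $\operatorname{Tr}G_i\le(\beta+u\gamma)^2$. Since the square root is operator monotone, we may take $D_i=G_i^{1/2}$. The same argument applied to $X(u)^*$ gives the $C_i$. This proves (7).

The function $f(u)=\|X(u)\|_p^p$ is convex. Since $P$ is invertible, $X(u)$ is invertible and $f$ is smooth outside a finite set that does not contain $0$. Outside that set, Lemma 6, Lemma 5, (7) and the bound $\|\cdot\|_p\le\kappa\|\cdot\|_r$ on $M_N$ give
$$\frac{f''(u)}{p(p-1)}\ \ge\ \sum_{i,j}Q_p(V_{ij};C_i,D_j)\ \ge\ \sum_{i,j}\|V_{ij}\|_p^2\,\big(\kappa\,\ell_{ij}(u)\big)^{p-2}.$$
Because $P$ is block diagonal,
$$f(0)=\sum_ib_i^p\|Z_{ii}\|_p^p,\qquad f'(0)=p\operatorname{Re}\langle P|P|^{p-2},V\rangle=p\sum_ib_i^{p-1}\nu_{ii}\|Z_{ii}\|_p^p.$$
Finally, the distributional second derivative of a convex function is a positive measure. Therefore
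$$f(1)\ge f(0)+f'(0)+\int_0^1(1-u)f''(u)\,du ,$$
which gives (6). ∎

### 3.2 Norm compression

Let $m$ be a $d\times d$ matrix with nonnegative entries. Put $t=\operatorname{Tr}m$ and $m^\circ=m-(t/d)I$, and define
$$\gamma=\sqrt{\tfrac d{d-1}}\,\|m^\circ\|_2,\qquad\beta=\frac{t-\gamma}d,\qquad x(m)=(\beta+\gamma,\beta,\dots,\beta)\in\mathbb R^d .$$
Direct calculation gives
$$\sum_ix(m)_i=t,\qquad\|x(m)\|_2=\|m\|_2,\qquad\operatorname{Tr}(m-\beta I)=\|m-\beta I\|_2=\gamma .\tag{8}$$
So this $\gamma$ agrees with (5) when all $b_i=\beta$. Also, $\beta$ has the same sign as $t-\|m\|_2$.

We use the standard fact that
$$\begin{pmatrix}P&Y\\Y^*&P'\end{pmatrix}\ge0\quad\Longrightarrow\quad\|Y\|_r^2\le\|P\|_r\|P'\|_r .\tag{9}$$
For $X\ge0$ and $m$ as in (4), it gives $m_{ij}^2\le m_{ii}m_{jj}$, and hence $\|m\|_2\le\operatorname{Tr}m$. This inequality is strict after $X$ is replaced by $X+\epsilon I$.

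**Proposition 9.** Let $X\ge0$, $1\le p\le2$ and $m_{ij}=\|X_{ij}\|_p$. Then $x(m)$ has nonnegative entries and
$$\|X\|_p\ge\|x(m)\|_p .$$

*Proof.* Nonnegativity was just shown. By continuity we may assume $1<p<2$, $X>0$ and $\beta>0$. Apply (6) with $r=p$ and $b_i=\beta$. By (8) and the scalar Taylor formula,
$$\begin{aligned}\|X\|_p^p&\ge d\beta^p+p\beta^{p-1}\gamma+\gamma^2\int_0^1(1-u)\,p(p-1)(\beta+u\gamma)^{p-2}du\\&=(d-1)\beta^p+(\beta+\gamma)^p.\qquad∎\end{aligned}$$

For $d=2$, the vector $x(m)$ lists the eigenvalues of $m$, and Proposition 9 is King's inequality [12].

### 3.3 Entropy compression

For $\|X\|_2=1$ let $E(X)=-\operatorname{Tr}X^*X\log X^*X$. Using (4) with $r=2$, define
$$\Lambda(X)=E(X)-\sum_{i,j}m_{ij}^2E(Z_{ij}).$$
This function is continuous on the unit sphere, since $0\le E(Z_{ij})\le\log N$.

It is also nonnegative. Indeed, if $R_i$ is the $i$th block row of $X$, then $X^*X=\sum_iR_i^*R_i$ and $R_iR_i^*=\sum_jX_{ij}X_{ij}^*$. Applying concavity of entropy to both sums gives $\Lambda(X)\ge0$.

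**Proposition 10.** Let $\|X\|_2=1$, and use (4) and (5) with $r=2$. If $X\ge0$, or if all $b_i$ are equal, then
$$\Lambda(X)\ge\sum_i\big(\eta(b_i)+\eta'(b_i)\nu_{ii}\big)+\sum_{i,j}\nu_{ij}^2\int_0^1(1-u)\,\eta''(\ell_{ij}(u))\,du .\tag{10}$$
In particular, every block matrix with $\|X\|_2=1$ satisfies
$$\Lambda(X)\ge\varphi_d\big((\operatorname{Tr}m)^2/d\big).\tag{11}$$

*Proof.* By continuity, it suffices to prove (10) when all $X_{ii}$ are invertible. Then (6) holds with $r=2$ for every $1<p<2$, and $b,\nu,Z_{ij},\ell_{ij}$ do not depend on $p$. Both sides of (6) are smooth in $p$ near $2$. At $p=2$ both equal $1$, because
$$\sum_i(b_i^2+2b_i\nu_{ii})+\sum_{i,j}\nu_{ij}^2=\sum_{i,j}m_{ij}^2=1 .\tag{12}$$
The inequality is therefore preserved by the operation $-2\,\partial_p|_{p=2}$. This operation acts as follows.

- For $\|Z\|_2=1$, it sends both $\|Z\|_p^p$ and $\|Z\|_p^2$ to $E(Z)$.
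- It sends $x^p$, $px^{p-1}$ and $p(p-1)x^{p-2}$ to $\eta(x)$, $\eta'(x)$ and $\eta''(x)$, respectively.
- It sends $\kappa^{p-2}=N^{-(2-p)^2/(2p)}$ to $0$, so the dimension $N$ drops out.

By the product rule, the coefficient of $E(Z_{ii})$ on the right is $b_i^2+2b_i\nu_{ii}+\nu_{ii}^2=m_{ii}^2$. For $i\ne j$, the coefficient of $E(Z_{ij})$ is $\nu_{ij}^2=m_{ij}^2$. The remaining terms form the right side of (10), which proves (10).

If $\operatorname{Tr}m\le1$, then (11) just says $\Lambda(X)\ge0$. Otherwise the number $\beta$ of Section 3.2 is positive, and we take $b_i=\beta$. By (8) and Taylor's formula, the right side of (10) equals
$$(d-1)\eta(\beta)+\eta(\beta+\gamma).$$
The vector $x(m)$ has Euclidean norm $1$ and coordinate sum $\operatorname{Tr}m$. So this expression is $\varphi_d((\operatorname{Tr}m)^2/d)$ by definition. ∎

## 4. Proof of Theorem 1

By enlarging the spaces, assume $\dim A'=\dim B'=N$. First let $\omega$ be pure, with vector
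$$\sum_{i,j,k,l}(X_{ij})_{kl}\,|i\rangle_A|k\rangle_{A'}|j\rangle_B|l\rangle_{B'} .$$
Its entanglement entropy is $E(X)$. Use (4) with $r=2$. The marginal $\omega_{A'B'}$ is the mixture, with weights $m_{ij}^2$, of the pure states whose coefficient matrices are $Z_{ij}$. Hence
$$\sum_{i,j}m_{ij}^2E(Z_{ij})\ge E_F(\omega_{A'B'}).$$
Moreover,
$$\operatorname{Tr}\omega_{AB}\Phi=\frac1d\Big\|\sum_iX_{ii}\Big\|_2^2\le\frac{(\operatorname{Tr}m)^2}d .$$
Since $\varphi_d$ is nondecreasing and $\varphi_d\ge g_d$, inequality (11) gives (2) for pure states.

For a mixed state, apply this to each member of an optimal decomposition and average. Convexity of $g_d$ and of $E_F$ gives (2).

Now take $\omega=\rho_{d,F}\otimes\sigma$. Then (2) reads
$$E_F(\rho_{d,F}\otimes\sigma)\ge g_d(F)+E_F(\sigma)=E_F(\rho_{d,F})+E_F(\sigma).$$
Product decompositions give the reverse inequality. By induction, $E_F(\rho_{d,F}^{\otimes n})=n\,g_d(F)$, and (1) gives $E_C(\rho_{d,F})=g_d(F)$. ∎

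## 5. Multiplicativity and the strong converse

### Proof of Theorem 3

Product inputs give the inequality "$\ge$".

For the converse, recall that the $p\to q$ norm of a completely positive map is attained on a positive semidefinite input [19]. Let $q'\in[1,2]$ be the exponent conjugate to $q$. It then suffices to bound $\langle Y,(\Delta_\lambda\otimes\Omega)X\rangle$ for $X,Y\ge0$ with $\|X\|_p=\|Y\|_{q'}=1$.

Put $m_{ij}=\|X_{ij}\|_p$ and $\tilde m_{ij}=\|Y_{ij}\|_{q'}$, and let $t,\tilde t$ be the traces of $m,\tilde m$. By the Hölder and Cauchy–Schwarz inequalities,
$$\begin{aligned}\langle Y,(\Delta_\lambda\otimes\Omega)X\rangle&=\lambda\sum_{i,j}\langle Y_{ij},\Omega X_{ij}\rangle+\frac{1-\lambda}d\sum_{i,j}\langle Y_{ii},\Omega X_{jj}\rangle\\&\le\|\Omega\|_{p\to q}\Big(\lambda\langle\tilde m,m\rangle+\frac{1-\lambda}d\,t\tilde t\Big)\\&\le\|\Omega\|_{p\to q}\Big(\frac{t\tilde t}d+\lambda\|m^\circ\|_2\|\tilde m^\circ\|_2\Big).\end{aligned}$$

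The matrices $\operatorname{diag}x(m)$ and $\operatorname{diag}x(\tilde m)$ have traces $t$ and $\tilde t$. Their traceless parts have Hilbert–Schmidt norms $\|m^\circ\|_2$ and $\|\tilde m^\circ\|_2$, and both are nonnegative multiples of $|1\rangle\langle1|-I/d$. So the last bracket equals
$$\langle\operatorname{diag}x(\tilde m),\Delta_\lambda\operatorname{diag}x(m)\rangle\le\|\Delta_\lambda\|_{p\to q}\,\|x(m)\|_p\,\|x(\tilde m)\|_{q'} .$$
By Proposition 9, the last two factors are at most $1$. ∎

### Proof of Theorem 2

Put $p=2/(1+\varepsilon)$, with conjugate exponent $p'$. Write $g=g_d(F)$, $c=a\varepsilon$ and $W=I+c\Phi$. Identify vectors in $\mathbb C^d\otimes\mathbb C^d$ with their coefficient matrices. Then $W$ becomes the map $(1+c)\Delta_{1/(1+c)}$.

Since $W$ is a positive operator on Hilbert–Schmidt space, Cauchy–Schwarz gives
$$\|W\|_{p\to p'}=\max_{\|X\|_2=1}\frac{\langle X,WX\rangle}{\|X\|_p^2}.$$
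For a unit vector $X\in M_d$, let $f=\langle X,\Phi X\rangle$. The numerator is $1+cf\le e^{cf}$. Jensen's inequality gives $\|X\|_p^2\ge e^{\varepsilon E(X)}$, and (2) with trivial $A'B'$ gives
$$E(X)\ge g_d(f)\ge g+a(f-F).$$
Therefore $\|W\|_{p\to p'}\le e^{cF-\varepsilon g}$. By Theorem 3,
$$\|W^{\otimes n}\|_{p\to p'}\le e^{n(cF-\varepsilon g)}.$$

The state $\omega_n$ is a mixture of pure states of Schmidt rank at most $e^{nR}$. Their coefficient matrices satisfy $\|X\|_p^2\le e^{n\varepsilon R}$. Hence
$$\operatorname{Tr}\omega_nW^{\otimes n}\le e^{n(cF-\varepsilon(g-R))}.$$
On the other hand,
$$\operatorname{Tr}\rho_{d,F}W^{-1}=1-\frac{cF}{1+c}\le e^{-cF+c^2}.$$
Hölder's inequality gives
$$\Big\|\sqrt{\omega_n}\sqrt{\rho_{d,F}^{\otimes n}}\Big\|_1^2\le\big(\operatorname{Tr}\omega_nW^{\otimes n}\big)\big(\operatorname{Tr}\rho_{d,F}W^{-1}\big)^n ,$$
and the theorem follows. ∎

## 6. Exact log-Sobolev tensorization

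We first prove the estimate that removes one tensor factor.

**Lemma 11.** Let $\sigma_1=\operatorname{diag}(s_1,\dots,s_d)$ be a full-rank state. Let $X\ge0$ be a block matrix with $\|X\|_2=1$. Put $m_{ij}=\|X_{ij}\|_2$ and $f=\sum_i\sqrt{s_i}\,m_{ii}$. Then
$$\Theta(X):=-\Lambda(X)-\sum_{i,j}m_{ij}^2\log\sqrt{s_is_j}\ \le\ c(\sigma_1)(1-f^2).$$

*Proof.* Let $s=\min_is_i$ and $c=c(\sigma_1)$.

**Step 1: reduction to two scalar inequalities.** By continuity and the remark after (9), assume $\operatorname{Tr}m>1$. Then $\sqrt s<f\le1$. By the intermediate value theorem there is $\tau\ge0$ such that
$$f=\beta(1+s\tau),\qquad\text{where }\ \beta=(1+2s\tau+s\tau^2)^{-1/2}.$$
Choose $b_i=\beta\sqrt{s_i}$ in (5). Then
$$\gamma^2=1-2\beta f+\beta^2=\beta^2s\tau^2,\qquad1-f^2=(1-s)\gamma^2 .$$

Let $U$ be a random variable with density $2(1-u)$ on $[0,1]$, and define
$$L(v,v')=\mathbb E\log\frac{\frac12(\sqrt v+\sqrt{v'})+U\tau\sqrt s}{(vv')^{1/4}} .$$
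Substitute $\eta'(x)=-2x\log x^2-2x$ and $\eta''(x)=-4\log x-6$ in (10), and use $\log\sqrt{s_is_j}=\log(b_ib_j)-\log\beta^2$. This gives
$$\Theta(X)\le\log\beta^2+2\sum_ib_i\nu_{ii}+\sum_{i,j}\nu_{ij}^2\big(3+2L(s_i,s_j)\big).$$
By (12), $2\sum_ib_i\nu_{ii}=1-\beta^2-\gamma^2$. Thus
$$\Theta(X)\le T\big(\max_{i,j}L(s_i,s_j)\big),\qquad T(l):=\log\beta^2+1-\beta^2+2\gamma^2(1+l).$$

All $s_i$ lie in $[s,1-s]$. The function $L$ is convex in $(\log v,\log v')$, being an average of logarithms of sums of exponentials of affine functions. Its maximum on $[s,1-s]^2$ is therefore attained at a corner. Since $L$ is symmetric and $L(1-s,1-s)\le L(s,s)$, it remains to prove
$$T(L_0),\ T(L_1)\le c(1-f^2),\qquad\text{where }L_0=L(s,s),\ L_1=L(s,1-s).$$

**Step 2: the bound for $L_0$.** Put $x=1+U\tau$, so that $L_0=\mathbb E\log x$. Taylor's formula gives
$$(1+\tau)^2\log(1+\tau)^2=2\tau+\tau^2(3+2L_0).$$
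Let $\pi=\beta^2s(1+\tau)^2$, so that $1-\pi=\beta^2(1-s)$. Then
$$T(L_0)=\log\beta^2+\pi\log(1+\tau)^2=\pi\log\frac\pi s+(1-\pi)\log\frac{1-\pi}{1-s},\tag{13}$$
and $f=\sqrt{s\pi}+\sqrt{(1-s)(1-\pi)}$.

The classical two-point log-Sobolev inequality [20] states that $\operatorname{Ent}(h^2)\le c\operatorname{Var}(h)$ for the measure $(s,1-s)$. Applied to $h=(\beta(1+\tau),\beta)$, it gives $T(L_0)\le c(1-f^2)$.

**Step 3: the bound for $L_1$.** Define
$$w(v)=1-s+sv^2,\qquad H(v)=v^2\log v^2-s^{-1}w(v)\log w(v).$$
By (13), $T(L_0)=\beta^2sH(1+\tau)$. We have $H(1)=H'(1)=0$ and
$$\tfrac12H''(v)=\log\frac{v^2}{w(v)}+\frac{2(1-s)}{w(v)}.$$
Taylor's formula therefore gives $T(L_0)=\gamma^2\,\mathbb E\big[\frac12H''(x)\big]$.

Put $y=\frac12\log\frac{1-s}s\geq0$ and $\delta=1-e^{-y}\in[0,1)$. Then $L_1=\mathbb E\log\big(x+\frac12(e^y-1)\big)-\frac y2$. Since $T(L_1)=T(L_0)+2\gamma^2(L_1-L_0)$, we obtain
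$$T(L_1)=\gamma^2\,\mathbb E\,\Psi(x),\qquad\Psi(x)=\log\frac{\big(x+\frac12(e^y-1)\big)^2}{e^yw(x)}+\frac{2(1-s)}{w(x)} .$$
It suffices to prove the pointwise bound
$$\Psi(x)\le(1-s)c=y+y\coth y,\tag{14}$$
where $y\coth y$ is read as $1$ at $y=0$.

Write $x=e^y\tan\theta$, so that $w(x)=(1-s)/\cos^2\theta$. Using $\log v\le v-1$,
$$\begin{aligned}\Psi(x)&=\log\cosh y+\log\Big(2\big(\sin\theta+\tfrac\delta2\cos\theta\big)^2\Big)+2\cos^2\theta\\&\le\log\cosh y+1+\delta\sin2\theta+\tfrac{\delta^2}4(1+\cos2\theta)\\&\le\log\cosh y+1+\delta+\tfrac{\delta^2}4+\tfrac{\delta^3}{32}.\end{aligned}$$
The last line uses $\sqrt{\delta^2+\delta^4/16}\le\delta+\delta^3/32$.

We need two elementary estimates. First,
$$y\coth y-1=\sum_{k\ge1}\frac{\tanh^{2k}y}{2k+1}\ge\frac23\sum_{k\ge1}\frac{\tanh^{2k}y}{2k}=\frac23\log\cosh y .$$
Second, the bound $\log(1-v)\le-v-v^2/2$ with $v=\delta-\delta^2/2$ gives
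$$\log\cosh y=y+\log\big(1-\delta+\tfrac{\delta^2}2\big)\le y-\delta+\tfrac{\delta^3}2 .$$
Together they yield $1+\log\cosh y\le y\coth y+\frac13(y-\delta)+\frac16\delta^3$. Hence
$$\Psi(x)\le y\coth y+y-\tfrac23(y-\delta)+\tfrac14\delta^2+\tfrac{19}{96}\delta^3 .$$
Finally, $y=-\log(1-\delta)$ implies $\frac23(y-\delta)\ge\frac13\delta^2+\frac29\delta^3$. Since $\frac14<\frac13$ and $\frac{19}{96}<\frac29$, this proves (14). ∎

### Proof of Theorem 4

For any $Z$ with $\|Z\|_2=1$, put
$$\mathcal D_\sigma(Z)=\tfrac12D(Z^*Z\|\sigma)+\tfrac12D(ZZ^*\|\sigma).$$
We prove by induction on $n$ that
$$\mathcal D_\sigma(Z)\le\sum_kc(\sigma_k)\,\mathcal E_k(Z)\tag{15}$$
for all such $Z$. The case $n=0$, in which $Z$ is a scalar, is trivial.

As in [15], it suffices to treat positive matrices. Indeed, the map $T_k=\operatorname{Tr}_k(\sigma_k^{1/2}\,\cdot\,)$ is completely positive, and
$$\begin{pmatrix}|Z^*|&Z\\Z^*&|Z|\end{pmatrix}\ge0.$$
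By (9), $\|T_kZ\|_2^2\le\|T_k|Z^*|\|_2\,\|T_k|Z|\|_2$. Hence
$$\mathcal E_k(Z)\ge\tfrac12\mathcal E_k(|Z|)+\tfrac12\mathcal E_k(|Z^*|),$$
while $\mathcal D_\sigma(Z)=\frac12\mathcal D_\sigma(|Z|)+\frac12\mathcal D_\sigma(|Z^*|)$.

So let $X\ge0$ with $\|X\|_2=1$, and write $\sigma=\sigma_1\otimes\sigma'$. Decompose $X$ into blocks in an eigenbasis of $\sigma_1$, and use (4) with $r=2$. Expanding $\log\sigma$ gives
$$\mathcal D_\sigma(X)=\Theta(X)+\sum_{i,j}m_{ij}^2\,\mathcal D_{\sigma'}(Z_{ij}).$$
The Dirichlet forms satisfy
$$\mathcal E_1(X)=1-\Big\|\sum_i\sqrt{s_i}X_{ii}\Big\|_2^2\ge1-f^2,\qquad\mathcal E_k(X)=\sum_{i,j}m_{ij}^2\,\mathcal E_k(Z_{ij})\quad(k\ge2).$$
Lemma 11 bounds $\Theta(X)$ by $c(\sigma_1)\mathcal E_1(X)$, and the induction hypothesis bounds each $\mathcal D_{\sigma'}(Z_{ij})$. This proves (15), and hence (3).

By (3), $\alpha_2(\sum_k\mathcal L_{\sigma_k})\ge\min_k1/c(\sigma_k)$, which equals $\min_k\alpha_2(\mathcal L_{\sigma_k})$ by the one-site formula of [15]. The reverse inequality follows by testing on $X=X_k\otimes\bigotimes_{l\ne k}\sigma_l^{1/2}$. ∎
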